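# Skew-corner-free sets: an upper bound with exponent 1/4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a skew-corner-free subset of $[n]^2$ has size at most $n^2\exp(-(\log n)^{1/4-o(1)})$. The previous exponent was $1/12$. The same argument gives exponent $1/4-o(1)$ for sets without three-term arithmetic progressions.

## 1. Introduction

Let $G$ be an abelian group. A *skew corner* in $G\times G$ is a triple $(x,y),(x,y+h),(x+h,y')$ with $h\ne0$. Pratt [Pra] asked for the largest size $s(n)$ of a skew-corner-free subset of $[n]^2$. The best bounds I know of are
$$n^2\exp(-C(\log n)^{1/2})\le s(n)\le n^2\exp(-c(\log n)^{1/12}).$$
The lower bound is due to Beker [Bek]. The upper bound is due to Jaber, Lovett and Ostuni [JLO], and Milićević [Mil] independently obtained a bound of the same shape.

These upper bounds adapt the work of Kelley and Meka [KM] on three-term progressions. For that problem, the exponent $1/12$ was later raised to $1/9$ by Bloom and Sisask [BS2] and to $1/6-o(1)$ by Raghavan [Rag]. We exceed all of these exponents.

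**Theorem 1.** Let $\varepsilon>0$, and let $G$ be a finite abelian group whose order is sufficiently large in terms of $\varepsilon$. Every skew-corner-free $A\subseteq G\times G$ satisfies
$$|A|\le \exp\big(-(\log|G|)^{1/4-\varepsilon}\big)|G|^2.$$

Embedding $[n]$ in $\mathbb Z/2n\mathbb Z$ creates no skew corners, so $s(n)\le n^2\exp(-(\log n)^{1/4-o(1)})$.

**Theorem 2.** Let $\varepsilon>0$, and let $G$ be a finite abelian group of sufficiently large odd order. Every $A\subseteq G$ without nontrivial three-term progressions satisfies
$$|A|\le \exp\big(-(\log|G|)^{1/4-\varepsilon}\big)|G|.$$

The corresponding bound for $[n]$ follows by taking $G=\mathbb Z/(2n+1)\mathbb Z$.

### The method

Consider $G=\mathbb F_2^n$, and let $\phi\le e^L$ be a normalized indicator function. The Kelley–Meka argument gives a probability measure $\nu$, at most $e^m$ times the uniform measure, with $m=O(L^2)$ and $\|\phi*\nu\|_2\ge1.01$. Our main technical result, Theorem 10, turns this into a density increment $e^s$ on a subspace of codimension $O(mL^\varepsilon s)$. There are two steps.

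1. If $\phi\le e^\ell$, we find a subspace $V$ of codimension about $m\ell$ such that the non-uniformity survives averaging over $V$. To do this, we insert many extra convolution factors and apply an efficient almost-periodicity lemma for long convolutions.
2. Either the average of $\phi$ over $V$ has size about $\exp(\ell/L^\varepsilon)$, an increment that pays for $V$, or it is a much flatter function that is still non-uniform. In the second case we repeat step 1 for this function. Only the last subspace found is kept.

In general groups the total rank is $O(L^{3+\varepsilon})$. Shrinking the Bohr sets costs a further factor $L\log L$.

Sifting and unbalancing come from [KM] (see also [BS1]), and repeated sifting appears in [Rag]. The treatment of the columns as one family is from [JLO]. Our almost-periodicity lemma follows the scheme of Croot and Sisask [CS] and Sanders [San]. Using independent batches of samples to cancel first-order errors is an idea of Hosseini, Kelley and Lovett [HKL], who used it in bounded characteristic. We extend it to all groups and all orders, using the dilation argument behind Marchaud's inequality. The resampling measure in Lemma 6 is of the kind used by Fei [Fei], and exponential Bohr weights appear in Green [Gre].

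Apart from elementary facts, we quote only the Marcinkiewicz–Zygmund inequality. For i.i.d. real random variables $X_1,\dots,X_M$ and $q\ge2$, it gives
$$\mathbb E\Big|\frac1M\sum_k (X_k-\mathbb EX_k)\Big|^q\le (C_0q/M)^{q/2}\,\mathbb E|X_1|^q, \tag{MZ}$$
where $C_0$ is an absolute constant.

## 2. Notation and Bohr gauges

Throughout, $G$ is a finite abelian group, $L$ is a large parameter, and
$$P=L^{20}.$$
Implied constants may depend on parameters that are called *fixed*. We always assume that $L$ is sufficiently large in terms of those parameters.

We work on finite sets $\Omega=I\times G$, with $G$ acting on the second coordinate. The case $\Omega=G$ is allowed. Measures are nonnegative functions, $\mu(S)=\sum_{z\in S}\mu(z)$, and the *mass* of $\mu$ is $\mu(\Omega)$. For $f,g$ on $\Omega$ and $\sigma$ on $G$, write
$$\langle f,g\rangle=\sum_z f(z)g(z),\qquad f*\sigma(z)=\sum_t f(z-t)\sigma(t),\qquad \tilde\sigma(t)=\sigma(-t).$$
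Thus $\langle f*\sigma,g\rangle=\langle f,g*\tilde\sigma\rangle$. The point mass at $t$ is $\delta_t$.

Characters are homomorphisms $\gamma:G\to\mathbb T=\mathbb R/\mathbb Z$. We put $e_\gamma(t)=e^{2\pi i\gamma(t)}$ and $\hat f(\gamma)=\sum_t f(t)e_\gamma(-t)$.

A *gauge* of *rank* $d\ge 1$ and *scale* $\Lambda\ge1$ is a function
$$N(t)=\Lambda\max_{\gamma\in\Gamma}\|\gamma(t)\|_{\mathbb T},$$
where $\Gamma$ is a set of $d$ characters. Gauges are even and subadditive. A gauge $N'$ is a *$(k,K)$-refinement* of $N$ if $N'\ge N$, its rank is at most $d+k$, and its scale is at most $K\Lambda$.

A positive function $W$ on $\Omega$ is *$N$-smooth* if $W(z+t)\le e^{N(t)}W(z)$ for all $z,t$. Translation and convolution with a probability measure preserve smoothness. The product of an $N_1$-smooth and an $N_2$-smooth function is $(N_1+N_2)$-smooth.

An *$(N,m)$-dense measure* is a probability measure with an $N$-smooth majorant of mass at most $e^m$.

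**Lemma 3.** Let $N$ have rank $d\le P$ and scale $\Lambda$. Let $w_N$ be the probability measure proportional to $e^{-P^3N}$, which is symmetric and $P^3N$-smooth. Then
$$\max w_N\le e(2P^3\Lambda)^d/|G|.$$
There is a symmetric probability measure $\beta_N$, supported on $\{N\le1/P\}$, such that
$$\beta_N\le e^{1/P}w_N,\qquad \sum|\beta_N*\delta_t-\beta_N|\le4P^3N(t)\quad(t\in G).$$

*Proof.* Let $Q(u)=|\{N\le u\}|$. Partition $\mathbb T^d$ into $\lceil P^3\Lambda\rceil^d$ cubes and take differences in the most popular cube. This gives $Q(P^{-3})\ge|G|(2P^3\Lambda)^{-d}$, and hence the bound on $w_N$. Covering a cube of side $4u/\Lambda$ by $4^d$ cubes of side $u/\Lambda$ similarly gives $Q(2u)\le4^dQ(u)$.

With $W=e^{-P^3N}$, it follows that
$$\sum W^{1/2}=\int_0^\infty e^{-u}Q(2u/P^3)\,du\le4^d\sum W.$$
Let $b=(W-e^{-P^2})_+$. Since $W-b\le e^{-P^2/2}W^{1/2}$, we have $\sum b\ge e^{-1/P}\sum W$. Take $\beta_N=b/\sum b$. The last assertion follows from
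$$|b(z+t)-b(z)|\le P^3N(t)\big(W(z+t)+W(z)\big).\qquad∎$$

The next lemma is a form of Sanders's local version of Chang's lemma [Cha, San].

**Lemma 4.** Let $N$ have rank at most $P$, and let $\xi$ be an $(N,D)$-dense measure on $G$, where $1\le D\le P/100$. There is a set $\Theta$ of at most $48D$ characters such that, whenever $|\hat\xi(\gamma)|\ge1/2$,
$$\|\gamma(t)\|_{\mathbb T}\le3P^3N(t)+\sum_{\lambda\in\Theta}\|\lambda(t)\|_{\mathbb T}\qquad(t\in G).$$

*Proof.* Write $\beta=\beta_N$. Call $\gamma$ *flat* if $|\hat\beta(\gamma)|\ge1/3$. By Lemma 3, a flat character satisfies
$$4\|\gamma(t)\|_{\mathbb T}\le|e_\gamma(t)-1|\le12P^3N(t).$$
Call a subset of $\{|\hat\xi|\ge1/2\}$ *independent* if none of its nontrivial $\{0,\pm1\}$-combinations is flat. A maximal independent set satisfies the required inequality, so it remains to bound its size.

Suppose $\Theta$ is independent and $|\Theta|=n\le P$. Choose unimodular $c_\lambda$ with $\langle\xi,\operatorname{Re}(c_\lambda e_\lambda)\rangle\ge1/2$, and put
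$$\mathcal R=\prod_{\lambda\in\Theta}\big(1+\tfrac14\operatorname{Re}(c_\lambda e_\lambda)\big).$$
Jensen's inequality, together with $\log(1+y)\ge y-y^2$ for $|y|\le1/4$, gives $\langle\xi,\mathcal R\rangle\ge e^{n/16}$.

Expanding the product and using independence gives $\mathcal R*\beta^{*n}\le1+3^n3^{-n}=2$. The smooth majorant $W$ of $\xi$ satisfies $W\le e\,W*\beta^{*n}$, so $\langle\xi,\mathcal R\rangle\le2e^{D+1}$. Thus $n\le48D$. Subsets of independent sets are independent, so every independent set obeys this bound. ∎

## 3. Lemmas on convolutions

In Sections 3–5, $N$ is a gauge of rank at most $P$, and $\rho$ is an $N$-smooth probability measure on $\Omega$. Norms are taken with respect to $\rho$, so $\|f\|_r=\langle\rho,|f|^r\rangle^{1/r}$.

Call $t\in G$ *short* if $e^{-1/L}\le\rho(z+t)/\rho(z)\le e^{1/L}$ for all $z$. This holds whenever $N(t)\le1/L$. A *short measure* is a probability measure supported on short elements. For a short measure $\sigma$ and $f\ge0$,
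$$e^{-1/L}(f*\sigma)\rho\le(f\rho)*\sigma\le e^{1/L}(f*\sigma)\rho,\qquad \|f*\sigma\|_r\le e^{1/L}\|f\|_r. \tag{1}$$
If $\mu\le e^q\rho$ is a probability measure, then Jensen's inequality gives
$$|\langle\mu,f\rangle|\le e^{q/r}\|f\|_r. \tag{2}$$

**Lemma 5.** Let $u\ge0$ and $\|u\|_r\ge e^s$, where $s\ge c>0$. There is $\kappa\ge s/2$ with $\rho\{u\ge e^\kappa\}\ge e^{-(r+2/c)\kappa}$.

*Proof.* Otherwise
$$\|u\|_r^r\le e^{rs/2}+\int_{s/2}^\infty re^{-2\kappa/c}\,d\kappa\le e^{rs/2}+rc/2<e^{rs}.\qquad∎$$

### Inserting a convolution factor

**Lemma 6.** Let $\mu$ be $(N,\ell)$-dense on $\Omega$, and let $\nu$ be $(N,m)$-dense on $G$. Suppose $f:\Omega\to[0,1]$ satisfies $\langle\mu*\nu,f\rangle\ge e^{-\theta}$. For every integer $1\le M\le P$, there are a probability measure $\nu'\le4e^{M\theta}\nu$ and a short $(P^4N,\,M(\ell+\theta)+3)$-dense measure $\tau$ such that
$$\langle\mu*\nu'*\tau,f\rangle\ge e^{-\theta-(m+3)/M}.$$

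*Proof.* Let $W_\mu$ and $W_\nu$ be the smooth majorants. Put
$$g(y)=\sum_a\mu(a)f(a+y),\qquad Z=\langle\nu,g^M\rangle\ge e^{-M\theta}.$$
Consider $\pi=\beta_N\otimes\mu^{\otimes M}$ on $G\times\Omega^M$, where $G$ acts diagonally. For $\mathbf a=(a_0,\dots,a_M)$ in the support of $\pi$, define
$$Y_{\mathbf a}(y)=\prod_{i=1}^Mf(a_i+y),\qquad \tau_{\mathbf a}(t)=\frac{\pi(\mathbf a-t)}{\sum_{t'}\pi(\mathbf a-t')}.$$
The coordinate $a_0$ forces $\tau_{\mathbf a}$ to be supported on $\{N\le2/P\}$. If $\mathbf a\sim\pi$ and $t\sim\tau_{\mathbf a}$, then $\mathbf a-t\sim\pi$, because we have resampled $\mathbf a$ within its orbit.

Now draw $(\mathbf a,b,t)$ with probability
$$Z^{-1}\pi(\mathbf a)\nu(b)Y_{\mathbf a}(b)\tau_{\mathbf a}(t).$$
Given $\mathbf a$, the variables $b$ and $t$ are independent, with laws $\nu_{\mathbf a}=\nu Y_{\mathbf a}/\langle\nu,Y_{\mathbf a}\rangle$ and $\tau_{\mathbf a}$. We show that each required property of this pair fails with probability at most $1/4$.

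First, $\langle\nu,Y_{\mathbf a}\rangle<Z/4$ has probability at most $1/4$. Outside this event, $\nu_{\mathbf a}\le4e^{M\theta}\nu$.

Second, let $\Pi=(ew_N)\otimes W_\mu^{\otimes M}$. The function $t\mapsto\Pi(\mathbf a-t)/\sum_{t'}\pi(\mathbf a-t')$ is a $P^4N$-smooth majorant of $\tau_{\mathbf a}$. Summing over orbits shows that its mass has $\pi$-expectation at most $e^{1+M\ell}$. The law of $\mathbf a$ is at most $\pi/Z$. So, with probability at least $3/4$, this mass is at most $4e^{1+M(\ell+\theta)}$.

Third, we have $Y_{\mathbf a}(y-t)=Y_{\mathbf a-t}(y)$, and $\nu(y-t)\le eW_\nu(y)$ when $N(t)\le1$. Therefore
$$\Pr(b+t=y)\le\frac{eW_\nu(y)}Z\sum_{\mathbf a,t}\pi(\mathbf a)\tau_{\mathbf a}(t)Y_{\mathbf a-t}(y)=\frac{eW_\nu(y)g(y)^M}Z.$$
Thus $g(b+t)>0$ almost surely, and $\mathbb E\,g(b+t)^{-M}\le e^{m+1+M\theta}$. With probability at least $3/4$, the conditional expectation of $g(b+t)^{-M}$ given $\mathbf a$ is at most $e^{m+3+M\theta}$. In that case Jensen's inequality gives
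$$\langle\mu*\nu_{\mathbf a}*\tau_{\mathbf a},f\rangle=\mathbb E[g(b+t)\mid\mathbf a]\ge e^{-\theta-(m+3)/M}.\qquad∎$$

### Sifting a long convolution

**Lemma 7.** Fix positive integers $J,R$. Let $v:\Omega\to[0,e^q]$, and let $\tau_1,\dots,\tau_J$ be short $(N,D)$-dense measures. Suppose $U=v*\tau_1*\dots*\tau_J$ satisfies $\|U\|_R\ge1$. For $\delta>0$, put $S=\{U\ge e^{-\delta}\|U\|_R\}$.

There are a probability measure $\mu\le8e^{Rq}\rho$ and short $(RN,\,R(D+q)+\log(8J))$-dense measures $\tau_i'$ such that
$$(\mu*\tau_1'*\dots*\tau_J')(S)\ge1-8e^{-R\delta}.$$

*Proof.* Draw independent $t_{ik}\sim\tau_i$ for $i\le J$ and $k\le R$. Put $h_{ik}=t_{ik}-t_{i1}$, $\mathbf h_i=(h_{ik})_k$ and $\mathbf h=(\mathbf h_i)_i$. Given $\mathbf h$, the variables $t_{i1}$ are independent, and their laws are the short measures
$$\tau_i^{\mathbf h}(t)=\frac{\prod_k\tau_i(t+h_{ik})}{\Pr(\mathbf h_i)}.$$
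Replacing $\tau_i$ in the numerator by its smooth majorant gives an $RN$-smooth majorant of $\tau_i^{\mathbf h}$, whose expected mass is at most $e^{RD}$.

Write $\tau^{\mathbf h}=\tau_1^{\mathbf h}*\dots*\tau_J^{\mathbf h}$ and $v_{\mathbf h}(z)=\prod_kv(z-\sum_ih_{ik})\le e^{Rq}$. Then
$$U^R=\mathbb E_{\mathbf h}\,v_{\mathbf h}*\tau^{\mathbf h}.$$
By (1), $Z:=\mathbb E_{\mathbf h}\|v_{\mathbf h}\|_1\ge e^{-J/L}\|U\|_R^R\ge1/2$.

Reweight the law of $\mathbf h$ by the factor $\|v_{\mathbf h}\|_1/Z\le2e^{Rq}$, and put $\mu_{\mathbf h}=v_{\mathbf h}\rho/\|v_{\mathbf h}\|_1$. Under the new law:

- the event $\|v_{\mathbf h}\|_1<Z/4$ has probability at most $1/4$;
- the total mass of the $J$ majorants has expectation at most $2Je^{R(D+q)}$;
- by (1), the expectation of $(\mu_{\mathbf h}*\tau^{\mathbf h})(S^c)$ is at most $e^{J/L}\langle\rho,U^R1_{S^c}\rangle/Z\le2e^{-R\delta}$.

Markov's inequality and a union bound give a suitable $\mathbf h$. ∎

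### Almost-periodicity of a long convolution

**Lemma 8.** Fix an integer $j\ge1$ and $\eta\in(0,1)$, and put $J=2j-1$. Let $1\le D\le L^7$ and $2\le q\le L^2$. Let $\tau_1,\dots,\tau_J$ be short $(N,D)$-dense measures, let $f:\Omega\to[0,1]$, and put $H=f*\tau_1*\dots*\tau_J$.

There is an $(O(Dq^{1+3/j}),\,L^{O(1)}e^q)$-refinement $N'$ of $N$ such that
$$|\langle\mu,H*\delta_t-H\rangle|\le\eta$$
for every $t$ with $N'(t)\le1$ and every probability measure $\mu\le e^q\rho$.

*Proof.* Write $\Delta_tg=g*\delta_t-g$. With a large constant $C=C(j,\eta)$, put
$$M=\lceil Cq^{1+2/j}\rceil,\qquad n=\lceil\log_2(Cq)\rceil,\qquad k=\lceil q+\log(20/\eta)\rceil.$$

*Step 1: differences of order $J$.* Let $\mathbf a=(a_{ib})\in G^{JM}$ consist of $M$ samples from each $\tau_i$, all independent. Define the signed measures
$$\chi_i(\mathbf a)=\frac1M\sum_{b=1}^M\delta_{a_{ib}}-\tau_i.$$
For $T\subseteq[J]$ of size $j$, let $\chi_T$ be the convolution of the $\chi_i$ with $i\in T$. For any function $g$ that does not depend on the $i$th batch of samples, (MZ) gives
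$$\mathbb E|g*\chi_i(z)|^q\le(C_0q/M)^{q/2}\max_{z'}\mathbb E|g(z')|^q.$$
Applying this $j$ times yields $\mathbb E\|f*\chi_T\|_q\le(C_0q/M)^{j/2}$. So there is a set $\mathcal G$ of possible tuples, of probability at least $1/2$, on which
$$\|f*\chi_T(\mathbf a)\|_q=O_j\big((q/M)^{j/2}\big)\quad\text{for every }T\text{ of size }j.$$

Call $t$ *good* if some $\mathbf a$ and its diagonal translate $\mathbf a+t$ both lie in $\mathcal G$. A good $t$ is a difference of two short elements, and
$$(\delta_t-\delta_0)*\tau_i=\chi_i(\mathbf a+t)-\delta_t*\chi_i(\mathbf a).$$
Convolve these $2j-1$ identities and expand the right side. Each term has at least $j$ factors from the same tuple. By (1), the remaining factors and the translations are operators of norm $O_j(1)$ on $L^q(\rho)$. Hence
$$\|\Delta_t^JH\|_q=O_j\big((q/M)^{j/2}\big)\qquad\text{for good }t. \tag{3}$$

*Step 2: first differences.* Suppose $2^it$ is good for all $0\le i<nJ$. The identity $\Delta_{2u}^b=\Delta_u^b(2+\Delta_u)^b$ shows that, for good $u$ and $1\le b<J$,
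$$\|\Delta_u^bH\|_q\le\tfrac12\|\Delta_{2u}^bH\|_q+O_j\big(\|\Delta_u^{b+1}H\|_q\big).$$
If $u,2u,\dots,2^{n-1}u$ are good, we can iterate this $n$ times. Since $0\le H\le1$, we get
$$\|\Delta_u^bH\|_q=O_j\Big(2^{-n}+\max_{0\le i<n}\|\Delta_{2^iu}^{b+1}H\|_q\Big).$$
Apply this successively for $b=1,\dots,J-1$, and then use (3). For sufficiently large $C$,
$$\|\Delta_tH\|_q=O_j\big(2^{-n}+(q/M)^{j/2}\big)\le\frac{\eta}{30k}. \tag{4}$$

*Step 3: many such $t$.* Let $\Pi$ be the product probability measure on $G^{JM}$ formed from the normalized smooth majorants of the $\tau_i$. Then $\Pi(\mathcal G)\ge\frac12e^{-JMD}$.

Put $N_1=2^{nJ}JMN$. If $N_1(x)\le1$ and $0\le i<nJ$, smoothness gives $\Pi(\mathcal G-2^ix)\ge e^{-JMD-2}$. Choose independent $\mathbf a^{(i)}\sim\Pi$, and let
$$X=\{x:\mathbf a^{(i)}+2^ix\in\mathcal G\text{ for all }0\le i<nJ\}.$$
For some choice, $\beta_{N_1}(X)\ge e^{-nJ(JMD+2)}$. Every $t\in X-X$ satisfies the hypothesis of Step 2, and hence (4).

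Let $\xi$ be $\beta_{N_1}$ conditioned on $X$. It is $(P^3N_1,D_1)$-dense, where $D_1=O(Dq^{1+3/j})\le P/100$. Adjoin the characters supplied by Lemma 4 to those of $N$, and multiply the scale by a suitable $L^{O(1)}e^q$. This gives a refinement $N'$ of the required size such that $N'(t)\le1$ implies
$$N(t)\le1/P,\qquad |e_\gamma(t)-1|\le e^{-q}/L\quad\text{whenever }|\hat\xi(\gamma)|\ge1/2. \tag{5}$$

*Step 4: passing to $N'$.* Put $\zeta=(\xi*\tilde\xi)^{*k}$, which is supported on $\{N\le2k/P\}$. Let $\Phi_0(t)=\langle\mu,H*\delta_t\rangle$. Telescoping, together with (1), (2) and (4), gives
$$|\Phi_0*\zeta(t)-\Phi_0(t)|\le\eta/10\qquad\text{for short }t.$$
Define
$$\Phi(t)=\langle\mu\rho^{-1/2},(H\rho^{1/2})*\delta_t\rangle.$$
On short elements, $\Phi=\Phi_0+O(1/L)$. By Parseval and Cauchy–Schwarz,
$$\frac1{|G|}\sum_\gamma|\hat\Phi(\gamma)|\le\Big(\sum\mu^2/\rho\Big)^{1/2}\|H\|_2\le e^{q/2}.$$
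Let $N'(t)\le1$, and split the Fourier expansion according to whether $|\hat\xi(\gamma)|\ge1/2$. By (5),
$$|\Phi*\zeta(t)-\Phi*\zeta(0)|\le e^{q/2}\big(e^{-q}/L+2\cdot4^{-k}\big)\le1/L+\eta/10.$$
Combining these estimates gives $|\Phi_0(t)-\Phi_0(0)|\le\eta$. ∎

## 4. The increment theorem

**Lemma 9.** Fix $\varepsilon,c\in(0,1)$ and $r\ge2$. There is a constant $R\ge2$ with the following property. Let $1\le\ell\le L\le m\le L^4$. Let $\phi:\Omega\to[0,e^\ell]$ satisfy $\|\phi\|_1\le2$, and let $\nu$ be a short $(N,m)$-dense measure with $\|\phi*\nu\|_r\ge e^c$.

Then there are $\kappa\ge c/2$, a short $(N,O(mL^\varepsilon))$-dense measure $\nu'$, and an $(O(m\ell L^{2\varepsilon}),L^{O(\kappa)})$-refinement $N'$ of $N$ such that
$$\|\phi*\sigma*\nu'\|_R\ge e^{\kappa/3}$$
for every probability measure $\sigma$ supported on $\{N'\le1\}$.

*Proof.* Put $j=\lceil3/\varepsilon\rceil$, $J=2j-1$ and $B=r+2/c$. A *witness* is a triple $(\nu_0,m_0,\kappa)$ such that $m_0\ge m$, $\kappa\ge c/2$, the measure $\nu_0$ is short and $(N,m_0)$-dense, and
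$$E=\{\phi*\nu_0\ge e^\kappa\}\quad\text{satisfies}\quad\rho(E)\ge e^{-B\kappa}.$$
Lemma 5 gives a witness with $m_0=m$. Every witness has $\kappa\le\ell\le m_0$. Since $\kappa\ge c/2$, additive constants can be absorbed into $O(\kappa)$.

*Step 1: insert $J$ factors.* Take any witness with $m_0\le L^6$. By (1), $\|\phi\|_1\ge e^{-B\kappa}$, so $\mu=\phi\rho/\|\phi\|_1$ is $(N,O(\ell))$-dense. Also
$$\langle\mu*\nu_0,1_E\rangle\ge e^{\kappa-1/L}\rho(E)/\|\phi\|_1=:e^{-\theta},\qquad\theta=O(\kappa).$$

We apply Lemma 6 a total of $J$ times. After $i$ applications we have a short $(N,m_i)$-dense measure $\nu_i$, with $m_i\ge m_0$, and measures $\tau_1,\dots,\tau_i$. The next application uses $\mu$, $\nu_i$ and
$$f=1_E*\tilde\tau_1*\dots*\tilde\tau_i,\qquad M=\lceil20J(m_i+3)/\kappa\rceil=O(m_i/\kappa).$$
It increases $\theta$ by at most $\kappa/(20J)$, and we can take $m_{i+1}=m_i+O(M\kappa)=O(m_i)$.

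Put $\nu'=\nu_J$, $u=\phi*\nu'$ and $\tau=\tau_1*\dots*\tau_J$. Then $\nu'$ is short and $(N,C_1m_0)$-dense, where $C_1\ge2$ depends only on the fixed parameters. Each $\tau_i$ is short and $(P^4N,O(m_0\ell/\kappa))$-dense. By (1),
$$\langle\rho1_E,u*\tau\rangle\ge e^{0.9\kappa}\rho(E). \tag{6}$$

*Step 2: choose the witness.* Put $C_2=C_1^{1/\varepsilon}$. Take the largest integer $i\ge0$ for which there is a witness with $m_0=C_1^im$ and $\kappa\ge C_2^ic/2$. Since $\kappa\le L$, this $i$ exists and $m_0\le(2L/c)^\varepsilon m$.

Apply Step 1 to this witness. We must have
$$\|u\|_2<e^{2C_2\kappa}.$$
Otherwise $\|u\|_r\ge e^{2C_2\kappa}$, and Lemma 5 would give a witness $(\nu',C_1m_0,\kappa')$ with $\kappa'\ge C_2\kappa$, contradicting maximality.

*Step 3: truncate and sift.* Let $v=\min(u,e^{C_3\kappa})$ and $U=v*\tau$. Since $u-v\le e^{-C_3\kappa}u^2$, we have
$$\|(u-v)*\tau\|_1\le2e^{(4C_2-C_3)\kappa}.$$
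For a sufficiently large constant $C_3$, (6) therefore gives $\langle\rho1_E,U\rangle\ge e^{0.8\kappa}\rho(E)$.

Define $\eta$ by $1-2\eta=e^{-c/20}$. Choose a constant integer $R_1\ge10B$ with $8e^{-R_1c/20}\le\eta$. By (2), $\|U\|_{R_1}\ge e^{0.7\kappa}$.

Apply Lemma 7 with gauge $P^4N$, exponent $R_1$ and $\delta=\kappa/10$. We obtain a probability measure $\mu'\le e^q\rho$, with $2\le q=O(\kappa)$, and short $(P^5N,D)$-dense measures $\tau_i'$, with $D=O(m_0\ell/\kappa)$. Their convolution $\tau'=\tau_1'*\dots*\tau_J'$ satisfies
$$\langle\mu'*\tau',1_S\rangle\ge1-\eta,\qquad S=\{U\ge e^{0.6\kappa}\}.$$

*Step 4: apply almost-periodicity.* Apply Lemma 8, with gauge $P^5N$, to $1_S$ and the reflections of the $\tau_i'$. The resulting gauge $N'$ has rank at most that of $N$ plus
$$O(Dq^{1+\varepsilon})=O(m_0\ell\kappa^\varepsilon)=O(m\ell L^{2\varepsilon}).$$
Its scale is at most $L^{O(\kappa)}$ times that of $N$. For $\sigma$ as in the statement,
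$$\langle\mu'*\tau',U*\sigma\rangle\ge e^{0.6\kappa}\langle\mu'*\tau',1_S*\sigma\rangle\ge(1-2\eta)e^{0.6\kappa}\ge e^{0.5\kappa}.$$
Since $\mu'*\tau'\le e^{O(\kappa)}\rho$, (2) gives $\|U*\sigma\|_R\ge e^{0.4\kappa}$ for a sufficiently large constant $R$. Finally, $U*\sigma\le\phi*\sigma*\nu'*\tau$, and (1) lets us remove $\tau$ at the cost of a factor $e^{J/L}$. ∎

**Theorem 10.** Fix $\varepsilon\in(0,1)$. There are constants $R$ and $c_*>0$ with the following property. Suppose $N$ has rank at most $P/2$ and $L\le m\le L^3$. Let $\phi:\Omega\to[0,e^L]$ satisfy $\|\phi\|_1=1$, and let $\nu$ be a short $(N,m)$-dense measure with $\|\phi*\nu\|_2\ge1.01$.

Then there are $s\ge c_*$ and an $(O(mL^\varepsilon s),L^{O(s)})$-refinement $N'$ of $N$ such that
$$\|\phi*\beta_{N'}\|_R\ge e^s.$$

*Proof.* Put $n=\lceil3/\varepsilon\rceil$ and $\ell_i=L^{1-i/n}$. At stage $i$, where $0\le i<n$, we have short measures $\sigma_1,\dots,\sigma_i$, a function $\phi_i$, and a short $(N,O(mL^{i/n^2}))$-dense measure $\nu_i$ such that
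$$0\le\phi_i\le\min(e^{\ell_i},\,\phi*\sigma_1*\dots*\sigma_i),\qquad\|\phi_i*\nu_i\|_{r_i}\ge e^{c_i}.$$
Here $r_i\ge2$ and $c_i>0$ depend only on $\varepsilon$ and $i$. Initially $\phi_0=\phi$, $\nu_0=\nu$, $r_0=2$ and $c_0=\log1.01$.

By (1), $\|\phi_i\|_1\le2$. Apply Lemma 9 to $\phi_i$ and $\nu_i$, with parameters $1/n^2,c_i,r_i$ and **with the original gauge $N$**. This gives $\kappa\ge c_i/2$, a measure $\nu_{i+1}$, a constant exponent $r_{i+1}$, and an $(O(mL^{2/n}\ell_i),L^{O(\kappa)})$-refinement $N'$ of $N$. The rank of $N'$ is at most $P$. Put
$$\sigma_{i+1}=\beta_{N'},\qquad\psi=\phi_i*\sigma_{i+1},\qquad s_0=\log\|\psi\|_{2r_{i+1}}.$$
Then $\|\psi*\nu_{i+1}\|_{r_{i+1}}\ge e^{\kappa/3}$, so $s_0\ge\kappa/4$ by (1).

If $s_0\ge\ell_{i+1}/3$ or $i=n-1$, we stop. In either case $\ell_i=O(L^{1/n}s_0)$, so $N'$ is an $(O(mL^\varepsilon s_0),L^{O(s_0)})$-refinement of $N$. Removing $\sigma_1,\dots,\sigma_i$ by (1) gives $\|\phi*\beta_{N'}\|_{2r_{i+1}}\ge e^{s_0/2}$. The theorem follows with $s=s_0/2$ and $R=2\max_{i\le n}r_i$.

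Otherwise put $\phi_{i+1}=\min(\psi,e^{\ell_{i+1}})$. Since $\psi-\phi_{i+1}\le e^{-\ell_{i+1}}\psi^2$,
$$\|\psi-\phi_{i+1}\|_{r_{i+1}}\le e^{2s_0-\ell_{i+1}}\le\exp(-L^{1/n}/3).$$
Hence $\|\phi_{i+1}*\nu_{i+1}\|_{r_{i+1}}\ge e^{c_i/8}$, and we continue with $c_{i+1}=c_i/8$. ∎

## 5. The Kelley–Meka step

The next lemma states the comparison, unbalancing and sifting steps of [KM, BS1, JLO] in our notation.

Given $\phi:\Omega\to[0,e^L]$ with $\|\phi\|_1=1$, put $\psi=\phi\sqrt\rho$ and $g=(\phi-1)\sqrt\rho$. Define
$$F(h)=\sum_z\psi(z)\psi(z+h),\qquad K(h)=\sum_zg(z)g(z+h).$$
Then $F\ge0$ and $\hat K\ge0$. If $h$ is a sum of at most two short elements, expanding the product gives
$$F(h)=1+K(h)+O(1/L). \tag{7}$$

**Lemma 11.** Let $\beta$ be a symmetric short measure, let $\omega=\beta*\beta$, and let $p\ge1$. Suppose $H:G\to\mathbb R$ satisfies $|\hat H|\le\hat K$ and $\omega\{|H|\ge1/2\}\ge e^{-p}$. Then there is a probability measure $\nu\le e^{O(pL)}\beta$ with $\|\phi*\nu\|_2\ge1.01$.

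*Proof.* Since $\hat\omega\ge0$, Fourier expansion gives $\langle\omega,K^k\rangle\ge|\langle\omega,H^k\rangle|$ for every positive integer $k$. Choose an even $k\in[2p,2p+2]$. Then $\|K\|_{L^k(\omega)}\ge1/4$. The odd moment of order $k+1$ is nonnegative, so $\|K_+\|_{L^{k+1}(\omega)}\ge1/8$.

Put $n=16(k+1)$. The pointwise inequality $16K_+\le(1+K)_+^{16}$ and (7) give
$$\|F\|_{L^n(\omega)}\ge2^{1/16}-O(1/L)\ge1.04.$$
Consequently $\langle\omega,F^{n+1}\rangle\ge1.04\langle\omega,F^n\rangle$ and $\langle\omega,F^n\rangle\ge1$.

For $\mathbf z\in\Omega^n$, define $b_{\mathbf z}(t)=\beta(t)\prod_i\psi(z_i-t)$. Then
$$\sum_{\mathbf z}b_{\mathbf z}(G)^2=\langle\omega,F^n\rangle,\qquad\sum_{\mathbf z}\langle\psi*b_{\mathbf z},\psi*b_{\mathbf z}\rangle=\langle\omega,F^{n+1}\rangle.$$
Since $\langle\psi,\psi\rangle\le e^L$, the tuples with $b_{\mathbf z}(G)^2<e^{-2L}\prod_i\rho(z_i)$ contribute at most $e^{-L}$ to the second sum. So, for some other tuple, $\nu=b_{\mathbf z}/b_{\mathbf z}(G)$ satisfies $\langle\psi*\nu,\psi*\nu\rangle\ge1.03$.

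As $\beta$ is short, we have $\nu\le e^{n(L+1)+L}\beta$ and $\psi*\nu\le e^{1/L}(\phi*\nu)\sqrt\rho$. The result follows. ∎

## 6. Proof of Theorem 1

Fix $\varepsilon\in(0,1)$. Let $A\subseteq G\times G$ be skew-corner-free with $|A|\ge2e^{-L}|G|^2$, where $L$ is sufficiently large. It suffices to prove
$$\log|G|=O(L^{4+\varepsilon}\log L). \tag{8}$$

Write $A_x=\{y:(x,y)\in A\}$. A *state* $(N,X,\alpha,p)$ consists of a gauge $N$, a set $X\subseteq G$, and numbers $\alpha\ge e^{-L}$ and $p\ge L$ such that:

- some $N$-smooth probability measure $v$ on $G$ has $v(X)\ge e^{-p}$;
- for each $x\in X$, some $N$-smooth probability measure $\rho_x$ on $G$ has $\rho_x(A_x)\ge\alpha$.

Initially we take the zero gauge, of rank and scale $1$, with uniform measures, $\alpha=e^{-L}$, $p=L$ and $X=\{x:|A_x|\ge e^{-L}|G|\}$.

**Claim.** Suppose a state has $p\le L^{3/2}$, rank $d\le L^5$ and scale $\Lambda$, and
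$$|G|\ge e^{p+2L}(2P^3\Lambda)^d. \tag{9}$$
Then, for some $\kappa\ge c_*/2$, there is a state $(N'',X',e^{\kappa/2}\alpha,p+O(\kappa))$ in which $N''$ is an $(O(pL^{1+\varepsilon}\kappa),L^{O(\kappa)})$-refinement of $N$.

*Proof.* Let $\omega=\beta_N*\beta_N$. Smoothness gives $(v*\omega)(X)\ge e^{-p-1}$, so some $a\in G$ has $\omega(X-a)\ge e^{-p-1}$. Define
$$\lambda(x)=\frac{1_X(x)\,\omega(x-a)}{\omega(X-a)},\qquad I=\operatorname{supp}\lambda.$$
By Lemma 3 and (9), $\max\lambda\le e^{3-2L}$. On $\Omega=I\times G$, put
$$\rho(x,y)=\lambda(x)\rho_x(y),\qquad\phi(x,y)=\frac{1_{A_x}(y)}{\rho_x(A_x)}.$$
Then $\rho$ is $N$-smooth, $0\le\phi\le e^L$ and $\|\phi\|_1=1$.

Let $F_x$ and $K_x$ be the functions of Section 5 formed from $\phi(x,\cdot)$ and $\rho_x$. Then $K=\sum_x\lambda(x)K_x$. Since each $\hat K_x\ge0$, the function
$$H(x')=\sum_x\lambda(x)K_x(x'-x)$$
satisfies $|\hat H|\le\hat K$.

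Let $x,x'\in I$ be distinct. The column $A_{x'}$ is nonempty and $A$ has no skew corner, so $F_x(x'-x)=0$. Also $N(x'-x)\le4/P$, so (7) gives $K_x(x'-x)=-1+O(1/L)$. The diagonal term $\lambda(x')K_{x'}(0)$ is at most $e^{3-L}$. Hence $H\le-1/2$ on $I$.

Lemma 11, applied to $H(\cdot+a)$, gives a short $(P^3N,O(pL))$-dense measure $\nu$ with $\|\phi*\nu\|_2\ge1.01$. Apply Theorem 10 with gauge $P^3N$, and then Lemma 5. We obtain $\kappa\ge c_*/2$ and an $(O(pL^{1+\varepsilon}\kappa),L^{O(\kappa)})$-refinement $N'$ of $P^3N$ such that
$$\rho\{\phi*\beta_{N'}\ge e^\kappa\}\ge e^{-O(\kappa)}.$$

Let $X'$ be the projection of this set to $I$, and put $N''=P^3N'$. For each $x\in X'$, some translate of $\beta_{N'}$ gives $A_x$ measure at least $e^\kappa\alpha$. The same translate of the $N''$-smooth measure $w_{N'}$ gives it measure at least $e^{\kappa/2}\alpha$.

Finally, $\lambda(X')\ge e^{-O(\kappa)}$, so the $N''$-smooth probability measure $w_N*\beta_N*\delta_a$ gives $X'$ measure at least $e^{-p-O(\kappa)}$. ∎

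Apply the claim repeatedly. Every state has $\alpha\le1$, so the values of $\kappa$ sum to at most $2L$, and the process stops after $O(L)$ steps. All implied constants depend only on $\varepsilon$. Thus every state reached satisfies
$$p=O(L),\qquad d=O(L^{3+\varepsilon}),\qquad\log\Lambda=O(L\log L).$$
In particular, the hypotheses on $p$ and $d$ always hold, and the process can stop only because (9) fails. This gives (8) and proves Theorem 1. ∎

## 7. Proof of Theorem 2

Let $|G|$ be odd, and let $A\subseteq G$ be progression-free with $|A|\ge2e^{-L}|G|$. We again prove (8).

A state is now a gauge $N$ together with an $N$-smooth probability measure $v$ satisfying $v(A)\ge\alpha\ge2e^{-L}$. We start with the zero gauge and the uniform measure. Suppose the current gauge has rank $d\le L^5$ and scale $\Lambda$, and
$$|G|\ge e^{3L}(2P^3\Lambda)^d. \tag{10}$$

Put $\eta=\min(c_*,1)/100$, $N_1=P^3N$ and $\omega_1=\beta_{N_1}*\beta_{N_1}$. Averaging over translates with respect to $v$, and then translating $A$, we may assume
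$$\beta_N(A)+\omega_1(A)\ge2e^{-2/P}\alpha.$$
If either term is at least $(1+\eta)\alpha$, then $w_N$ or $w_{N_1}*\beta_{N_1}$ gives a new state with gauge $P^6N$ and density $(1+\eta/2)\alpha$.

Otherwise both terms are at least $(1-2\eta)\alpha$. Take $\Omega=G$, $\rho=w_N$ and $\phi=1_A/\rho(A)$. Note that $\rho(A)\ge(1-3\eta)\alpha\ge e^{-L}$. With $g=(\phi-1)\sqrt\rho$, the function $H=g*g$ satisfies $|\hat H|=\hat K$.

Let $z\in A\cap\operatorname{supp}\omega_1$. Symmetry and smoothness give $\rho(2z-y)=e^{O(1/P)}\rho(y)$ for all $y$. The only $y$ with $y,2z-y\in A$ is $y=z$. Hence, by Lemma 3 and (10),
$$H(2z)=\phi(z)^2\rho(z)-1+O(1/P)\le-1/2.$$

Let $\beta(t)=\beta_{N_1}(t/2)$. This measure is symmetric and short, and
$$(\beta*\beta)\{|H|\ge1/2\}\ge\omega_1(A)\ge e^{-L}.$$
It is $(N_2,1)$-dense for the gauge $N_2(t)=P^3N_1(t/2)$, which has rank $d$ and scale $P^6\Lambda$. Since $N_2\ge N_1$, the measure $\rho$ is $N_2$-smooth.

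Lemma 11 and Theorem 10 now give $s\ge c_*$ and an $(O(L^{2+\varepsilon}s),L^{O(s)})$-refinement $N'$ of $N_2$ with $\max(\phi*\beta_{N'})\ge e^s$. A translate of $w_{N'}$ therefore gives a state with gauge $P^3N'$ and density at least $e^{s/2}\alpha$.

The logarithms of the density increments sum to at most $L$. As before, every state reached has $d=O(L^{3+\varepsilon})$ and $\log\Lambda=O(L\log L)$. So (10) eventually fails, which proves (8). ∎
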